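\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage[sort]{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{qu}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\FC}{\mathbb{T}}
\DeclareMathOperator{\wsat}{wsat}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\price}{price}
\newcommand{\Undef}{\mathsf{Undef}}
\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\Off}{\mathsf{Off}}

\title{Non-Computable Weak Saturation Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weak saturation number $\wsat(n,F)$ is the least number of edges in an $n$-vertex graph that can be completed by inserting edges one at a time, each creating a new copy of $F$. Alon proved in 1985 that $\wsat(n,F)=w_Fn+o(n)$ for some constant $w_F$. His proof gives neither a rate of convergence nor a way to compute the limit.

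We show that neither can be given, even for one fixed graph. We construct a connected graph $F$ such that $w_F$ is Turing equivalent to the halting problem, and such that $\wsat(n,F)-w_Fn$ eventually exceeds $n/g(n)$ for every computable, nondecreasing and unbounded function $g$. The proof treats weakly saturated graphs as keys of a hypergraph Horn function. Using implicate sets, we show that weak saturation simulates every local optimization problem on finite permutation actions. We then build one such problem that contains all subgroup tests, and apply the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In this paper we show that the leading coefficient of a weak saturation number can be a non-computable real, and that its error term can escape every computable sublinear bound.

Let $F$ be a graph. A graph on $n$ vertices is \emph{weakly $F$-saturated} if its missing edges can be inserted one at a time so that each lies in a copy of $F$ at the moment of its insertion. The least number of edges in such a graph is denoted by $\wsat(n,F)$. Bollob\'as~\cite{Bol68} introduced this quantity in 1968. Its value for cliques is a classical result of extremal combinatorics, see e.g.,~\cite{Fra82,Kal85,Alo85}. For general $F$, Alon~\cite{Alo85} proved that
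\begin{equation}\label{e-alon}
\wsat(n,F)=w_Fn+o(n),
\end{equation}
where $w_F$ is called the \emph{weak saturation limit} of $F$. Shapira and Tyomkyn~\cite{ST23} extended this to hypergraphs.

Alon's argument leaves open how large the error term can be and which limits can occur. Tuza~\cite{Tuz92} conjectured in 1992 that the error term is $O(1)$. This has been verified for several classes of graphs~\cite{TZ23}, and whenever $w_F$ is less than half of the minimum degree of $F$~\cite{AH25}. Terekhov and Zhukovskii~\cite{TZ23} asked how the values $w_F$ are distributed. Ascoli and He~\cite{AH25} determined the rational ones, and raised the problem of showing that extremal processes are always periodic. General lower bounds are developed in~\cite{TZ23,Ter26}, and the matroid method is known to miss $w_F$ for some graphs~\cite{TZ24}. The hardness results of~\cite{TT25,CX26} concern a different problem, in which $K_n$ is replaced by a host graph given as input.

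We prove that \eqref{e-alon} has no effective version. There is a connected graph $F$ such that no algorithm approximates the single number $w_F$ to arbitrary precision. Hence any lower bound method whose conclusions can be listed by an algorithm stays a fixed positive distance below $w_F$. For the same graph,
\[
\wsat(n,F)\ \geq\ w_Fn+\frac{n}{g(n)}\qquad\text{for all large } n,
\]
whenever $g$ is computable, nondecreasing and unbounded. For instance, $g$ may be the inverse Ackermann function. Thus Tuza's conjecture remains false when $O(1)$ is replaced by any such bound, and the term $o(n)$ in \eqref{e-alon} is best possible in this sense.

Our starting point is the theory of hypergraph Horn functions of B\'erczi, Boros and Makino~\cite{BBM}. The rule of weak saturation is \emph{circular} in their sense: any edge of a copy of $F$ is implied by the others. This is the main obstacle to encoding computations, because a rule written for one edge can also be run backwards. Their implicate sets remove it. We design a Horn function with one-directional rules whose bodies are implicate sets, and we assemble $F$ so that all of its copies are implicate sets of that function. The backward rules then give nothing new. The outcome is a general simulation theorem. Up to a linear term and a bounded error, every local minimization problem on finite permutation actions is a weak saturation problem. A representation of general Horn theories by hypergraph Horn functions, with freely chosen hyperedges, was given by Zhu~\cite{Zhu26}. In our setting all hyperedges must be copies of one graph.

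Several other ideas are borrowed. Charging each copy of a graph for all but one of its new edges follows~\cite{TZ23}. Combining several gadgets with a large clique into one graph follows~\cite{AH25}. The source of undecidability is the theorem on subgroup tests behind the refutation of the Aldous--Lyons conjecture~\cite{BCLV,BCV}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$~\cite{JNVWY}. It is the only deep result that we use without proof. That theorem concerns an infinite family of tests, whereas we need a single number. We therefore construct one local problem whose optimum is a weighted sum over all tests, and we decode this sum as one decodes Chaitin's halting probability~\cite{Cha75}.

\medskip
The paper proceeds as follows. Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:sim} proves the simulation theorem, and Section~\ref{sec:univ} constructs the universal local problem. Section~\ref{sec:main} combines the two into the main result, Theorem~\ref{t-main}. The last section lists some questions.

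\section{Preliminaries}
\label{sec:prelim}

\paragraph{Horn functions.}
We use the terminology of~\cite{BBM}, and write $B+e$ and $B-e$ for $B\cup\{e\}$ and $B\setminus\{e\}$. A \emph{definite Horn function} $h$ on a finite set $E$ is a conjunction of rules $B\to e$ with $B\subseteq E$ and $e\in E\setminus B$. A set is \emph{true} if it contains the head $e$ of every rule whose body $B$ it contains. The \emph{closure} $\FC_h(X)$ is the smallest true set containing $X$, and $X$ is a \emph{key} if $\FC_h(X)=E$. We call $B\to e$ an \emph{implicate} of $h$ if $e\in\FC_h(B)$.

A hypergraph $\cH\subseteq2^E$ defines the \emph{hypergraph Horn function} $\Phi_\cH$, whose rules are $(I-e)\to e$ for all $e\in I\in\cH$. A set $I$ is an \emph{implicate set} of $h$ if $(I-e)\to e$ is an implicate of $h$ for every $e\in I$. The family of these sets is denoted by $\cI(h)$. The following facts are contained in, or immediate from,~\cite[Section~3]{BBM}.

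\begin{lemma}\label{l-horn}
Let $h$ be a definite Horn function.
\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item The family $\cI(h)$ is closed under union.
\item If $B\in\cI(h)$ and $B\to e$ is an implicate of $h$, then $B+e\in\cI(h)$.
\item If $\cH\subseteq\cI(h)$, then every key of $\Phi_\cH$ is a key of $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarging the body of an implicate gives an implicate, which proves (a) and (b). In (c), every true set of $h$ is a true set of $\Phi_\cH$, so $\FC_{\Phi_\cH}(X)\subseteq\FC_h(X)$ for all $X$.
\end{proof}

\paragraph{Weak saturation.}
We identify subgraphs of $K_n$ with their edge sets. A \emph{copy} of a graph is always understood to come with its embedding. Let $\cH_F$ be the hypergraph on $E(K_n)$ formed by the copies of $F$. The weakly $F$-saturated graphs are exactly the keys of $\Phi_{\cH_F}$. For a graph $F$ with $v$ vertices and at least one edge, put
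\[
W(n)=\frac{\wsat(n,F)+v^2}{n}.
\]
This is a computable sequence of rationals. We need Alon's argument in the following form.

\begin{lemma}[see~\cite{Alo85}]\label{l-alon}
\mbox{}
\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item If a vertex $u$ has at least $v$ neighbors in a clique $Z$ of a graph, then the closure of this graph under $\Phi_{\cH_F}$ contains the clique $Z+u$.
\item For $n'\geq n\geq v$ we have $W(n')\leq W(n)+vn/n'$. Consequently, $w_F=\inf_{n\geq v}W(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
To insert a missing edge $uz$ with $z\in Z$, map an edge of $F$ onto $uz$ and the other vertices of $F$ to neighbors of $u$ in $Z$. This proves (a).

For (b), take $k=\lfloor n'/n\rfloor$ disjoint minimum weakly $F$-saturated graphs on $n$ vertices. Fix $v$ vertices of the first one. Join them to $v$ vertices of each of the other graphs, and to each of the fewer than $n$ leftover vertices. By (a) the result is weakly $F$-saturated. Hence $\wsat(n',F)+v^2\leq k(\wsat(n,F)+v^2)+vn$.
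\end{proof}

\paragraph{Actions and local costs.}
An \emph{action} of rank $d$ is a tuple $\sigma=(\sigma_1,\dots,\sigma_d)$ of permutations of a nonempty finite set $X$. Words in the generators and their inverses act on $X$ from the left. We often use the fact that a partial injection from $X$ to $X$ extends to a permutation.

A \emph{local cost} of rank $d$ and radius $r$ assigns a nonnegative integer $f(\sigma,x)$ to every action $\sigma$ and point $x$, depending only on which words of length at most $r$ fix $x$. It is thus given by a finite table. We put
\[
\opt_f(m)=\min_{\sigma:\,|X|=m}\ \sum_{x\in X}f(\sigma,x),
\qquad
\beta(f)=\inf_{m}\frac{\opt_f(m)}{m}.
\]
Taking disjoint unions shows that $\opt_f$ is subadditive, so $\opt_f(m)/m$ tends to $\beta(f)$.

\paragraph{Computability.}
A real is \emph{computable} if some algorithm approximates it to any requested precision. For Turing reducibility and the recursion theorem we refer to~\cite{Soa87}.

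A \emph{test} is a Boolean formula whose atoms are statements $\omega x=x$, where $\omega$ is a word. An action is \emph{perfect} for a test if the formula holds at every point $x$. The points at which it fails are \emph{rejected}.

\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}]\label{t-bclv}
There is an algorithm that, given a Turing machine $M$, outputs a test and a rational $\varepsilon>0$ with the following properties. If $M$ halts, then the test has a perfect action. If $M$ does not halt, then in every action at least an $\varepsilon$ fraction of the points are rejected.
\hfill$\Box$
\end{theorem}

This is the reduction from the halting problem obtained in~\cite{BCLV} by combining its second main theorem with the main theorem of~\cite{BCV}. A subgroup test is defined there as a probability distribution on finitely many such formulas. Taking the conjunction of the formulas in its support gives the statement above.

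\section{Simulating local costs by circular rules}
\label{sec:sim}

This section shows that every local cost is encoded by a weak saturation number.

\begin{theorem}\label{t-sim}
For every local cost $f$, one can construct a connected graph $F$ and positive integers $N$, $\kappa$ and $n_0$ such that, for all large $m$,
\begin{align}
\wsat(Nm+n_0,F)&\leq\kappa m+\opt_f(m)+\tbinom{n_0}{2},\label{e-upper}\\
\wsat(Nm,F)&\geq\kappa m+\opt_f(m).\label{e-lower}
\end{align}
In particular, $w_F=(\kappa+\beta(f))/N$.
\end{theorem}

Each point of an action will be represented by a dense rigid graph, and each arc by a complete bipartite graph. A point can join a large clique once its neighborhood looks like a piece of an action in which the costs have been paid.

\subsection{The construction}

Let $f$ have rank $d$, radius $r$ and values in $\{0,\dots,K\}$, where $d,r,K\geq1$. Choose an odd integer $t\geq3$ such that
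\begin{equation}\label{e-lambda}
\lambda:=t^2-1\ \geq\ 2K(2d+3)^r,
\end{equation}
and put
\[
P=(2d+1)\lambda/2,\qquad \Delta=4+t^2P,\qquad \Lambda=\Delta+P+1 .
\]

Let $k=2d+1$. Take disjoint sets $S_1,\dots,S_k$, called \emph{slots}. The \emph{ports} $S_1,\dots,S_{2d}$ have size $t$, and the \emph{meter} $S_k$ has size two. Take further disjoint sets $T_0,\dots,T_k$ with $|T_0|=2(k+1)\Lambda$ and $|T_j|=2j\Lambda$ for $j\geq1$. Let $H$ be the union of the cliques on $S_j\cup T_j$ for $1\leq j\leq k$ and the clique on $T_0\cup S_1\cup\dots\cup S_k$. Let $\eta$ be its maximum degree. Add a set $T_*$ of isolated vertices to $H$, so that the total number $N$ of vertices satisfies
\begin{equation}\label{e-N}
N\geq6(\eta+\Delta+2P+4).
\end{equation}
Let $C$ be the complement of $H$. We call the sets $S_j$, $T_j$ and $T_*$ the \emph{classes} of $C$. The graph $C$ is connected, and the union of its slots is independent. For $U\subseteq V(C)$, let $\mu(U)=\min\{|U|,N-|U|\}$, and let $\partial(U)$ be the number of edges of $C$ leaving $U$.

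\begin{lemma}\label{l-cell}
\mbox{}
\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item A permutation of $V(C)$ that preserves each class is an automorphism. Every other permutation maps at least $\Lambda$ edges to non-edges.
\item Every $U\subseteq V(C)$ satisfies $\partial(U)\geq\mu(U)N/3$ and $\sum_{u\in U}\deg u\geq2|E(C)||U|/N-\eta\mu(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adjacency depends only on the classes. The degree in $H$ is $0$ on $T_*$ and $2j\Lambda+|S_j|-1$ on $T_j$ for $j\geq1$. It is some $\delta\geq2(k+1)\Lambda$ on $T_0$, and $\delta+2j\Lambda$ on $S_j$. As $|S_j|\leq\Lambda$, the degrees of different classes differ by at least $\Lambda$. A permutation that does not preserve the classes therefore sends some vertex to a vertex whose degree in $C$ is smaller by at least $\Lambda$. This proves (a).

Every vertex of $C$ misses at most $\eta\leq N/6$ others, so $\partial(U)\geq\mu(U)(N/2-\eta)\geq\mu(U)N/3$. Every degree is within $\eta$ of the average degree. The deviations from the average over $U$ and over its complement have opposite sums, which gives the second inequality.
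\end{proof}

Put
\[
\kappa=|E(C)|+3+d\lambda,\qquad Q=\kappa+\lambda/2=|E(C)|+3+P,\qquad L=N+\Delta+2Q+3 .
\]
Let $X$ be a finite set with partial injections $\tau=(\tau_1,\dots,\tau_d)$ and \emph{charges} $c\colon X\to\{0,\dots,K\}$. The graph $G(X,\tau,c)$ consists of the following parts.
\begin{itemize}\itemsep0em
\item A clique on $z_1,\dots,z_L$, called the \emph{base}.
\item For each $x\in X$, a new copy of $C$, called the \emph{cell} of $x$. Both vertices of its meter are joined to $z_1,\dots,z_{c(x)+2}$.
\item Whenever $\tau_ix=y$, all $t^2$ edges between the port $S_i$ of $x$ and the port $S_{d+i}$ of $y$. These edges form a \emph{link}. We allow $x=y$.
\end{itemize}
Let $G_0$ be the graph of this form with one cell and no link. For $1\leq i\leq d$, let $G_i$ have two cells and one link of type $i$ between them, and let $G_i'$ have one cell and one link of type $i$. All charges in these graphs are zero. We call $K_L$, $G_0$, and the graphs $G_i$ and $G_i'$ \emph{basic}.

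A \emph{pattern} $\Pi$ is a set $X$ with partial injections $\tau$ and a \emph{root} $o\in X$ satisfying two conditions. Every element is within distance $2r$ of $o$, where distance is measured along arcs in either direction. All maps $\tau_i^{\pm1}$ are defined at the elements at distance less than $2r$ from $o$. There are finitely many patterns up to isomorphism.

Every word of length at most $r$ can be applied to an element within distance $r$ of the root, so $f$ has a value there. We take this value as its charge, give all other elements charge zero, and write $G_\Pi=G(X,\tau,c)$. Since $L>K+2$, no cell has a neighbor $z_L$.

We now define $F$. Take the graphs $G_0$, $G_i$ and $G_i'$, together with the graphs $G_\Pi+uz_L$ for all patterns $\Pi$ and all vertices $u$ of the root cell. Let $F$ be their union, where they share the base and are otherwise disjoint. Clearly $F$ is connected. We write $v=|V(F)|$.

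To analyze $F$, we use the definite Horn function $h$ on $E(K_n)$ with the following rules.
\begin{itemize}\itemsep0em
\item For every copy $J$ of a basic graph and every $e\in J$, the rule $(J-e)\to e$.
\item For every copy $J$ of a graph $G_\Pi+uz_L$, the single rule $(J-e)\to e$ in which $e$ is the image of $uz_L$.
\end{itemize}
Rules of the second kind have a prescribed direction. The next lemma shows that the circular rules of $F$ derive nothing that $h$ does not.

\begin{lemma}\label{l-implicate}
Every copy of $F$ is an implicate set of $h$. Hence every weakly $F$-saturated graph is a key of $h$.
\end{lemma}
\begin{proof}
Copies of basic graphs are implicate sets by definition. Each $G_\Pi$ is a union of copies of basic graphs. Indeed, a cell with positive charge is covered by copies of $G_0$ that use different pairs of base vertices. By Lemma~\ref{l-horn}(a), all copies of $G_\Pi$ are implicate sets. By Lemma~\ref{l-horn}(b), so are all copies of $G_\Pi+uz_L$. The claims follow from parts (a) and (c) of that lemma.
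\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{l-upper}
Inequality \eqref{e-upper} holds with $n_0=2v$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an optimal action on a set $X$ of size $m$, and put $c(x)=f(\sigma,x)$. Take $G(X,\sigma,c)$ and enlarge its base to a clique $Z$ on $n_0$ vertices. Delete one edge from each link. For each $x$, delete the edges from one vertex of its meter to $z_2,\dots,z_{c(x)+2}$. Each cell now contributes $|E(C)|+3+c(x)$ edges and each of the $dm$ links contributes $\lambda$. The total is the right-hand side of \eqref{e-upper}.

A copy of one of the constituents of $F$, with its base in $Z$ and its cells outside $Z$, extends to a copy of $F$ by placing the other constituents in $Z$. We may therefore insert any edge that completes such a copy. Copies of $G_0$ restore the deleted meter edges. Copies of $G_i$ and $G_i'$ then restore the links.

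The ball of radius $2r$ around any $x\in X$ is a pattern $\Pi$ with root $x$, and $G_\Pi$ is now present. Any vertex of $Z\setminus\{z_1,\dots,z_{K+2}\}$ can play the role of $z_L$. Thus every vertex of every cell obtains at least $v$ neighbors in $Z$. By Lemma~\ref{l-alon}(a), these vertices join the clique one after the other.
\end{proof}

\subsection{The lower bound}

Let $G$ be a weakly $F$-saturated graph on a vertex set $V$ of size $n=Nm\geq L$. We follow the closure of $G$ under $h$ with a structured graph $\Gamma$, and pay for the growth of $\Gamma$ with edges of $G$.

A \emph{state} is a partition of $V$ into a set $A$ of \emph{absorbed} vertices, a set of \emph{fresh} vertices, and a number of \emph{live cells}, each identified with $V(C)$. It comes with a graph $\Gamma$ consisting of all pairs in $A$, the copy of $C$ on each live cell, and some \emph{extra} edges. Every extra edge joins a slot of a live cell to $A$ or to a slot of a live cell. We require that each live cell meets at most $\Delta$ extra edges. In particular, fresh vertices are isolated in $\Gamma$.

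A copy of $C$ \emph{coincides} with a live cell if it is mapped onto that cell with each class preserved. It is \emph{irregular} unless it lies in $A$, consists of fresh vertices, or coincides with a live cell. If a graph $J$ has $p$ fresh vertices and meets $j$ live cells, we put
\[
\price(J)=pQ/N+jP .
\]

\begin{lemma}\label{l-price}
If $J$ is a copy of $K_L$ that does not lie in $A$, or an irregular copy of $C$, then $|J\setminus\Gamma|\geq\price(J)+1$.
\end{lemma}
\begin{proof}
Suppose that $J$ is a clique with $q\geq1$ vertices outside $A$. Each of them has degree less than $N+\Delta$ in $\Gamma$. Hence $|J\setminus\Gamma|\geq q(L-N-\Delta)/2\geq q(Q+1)$, while $\price(J)\leq qQ$.

Now let $J$ be an irregular copy of $C$. If it occupies exactly one live cell, then Lemma~\ref{l-cell}(a) gives $|J\setminus\Gamma|\geq\Lambda-\Delta=P+1$, as required.

Otherwise, partition $V(C)$ into the set $U$ mapped to fresh vertices, the set $U_0$ mapped to $A$, and the nonempty sets $U_1,\dots,U_j$ mapped to different live cells. None of these sets is all of $V(C)$. Put $\nu=\sum_{i=0}^j\mu(U_i)$. Then $\nu\geq\max\{1,j\}$. As $\mu$ is subadditive and invariant under complementation, we also have $\nu\geq\mu(U)$. The number of edges of $C$ that do not lie inside one of $U_0,\dots,U_j$ is
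\[
\frac12\sum_{u\in U}\deg u+\frac12\sum_{i=0}^j\partial(U_i).
\]
At most $j\Delta$ of them are mapped into $\Gamma$. By Lemma~\ref{l-cell}(b) and \eqref{e-N},
\[
|J\setminus\Gamma|\ \geq\ \frac{|U||E(C)|}{N}+\nu\Big(\frac N6-\frac\eta2-\Delta\Big)\ \geq\ \frac{|U||E(C)|}{N}+\nu(2P+4).
\]
The last expression is at least $|U|Q/N+jP+1$.
\end{proof}

In particular, a copy of $K_L$ in $\Gamma$ lies in $A$, and a copy of $C$ in $\Gamma$ lies in $A$ or coincides with a live cell.

We start from the state in which all vertices are fresh, and change it by the moves below. Each live cell has an \emph{account}, initially zero. To \emph{absorb} vertices means to move them to $A$ and add all new pairs in $A$ to $\Gamma$. To \emph{buy out} a graph means to pay $Q/N$ for each of its fresh vertices, absorb these vertices, and pay $P$ into the account of each live cell that it meets. At the end of each move, we absorb every live cell whose account has reached $P$, and call such a cell \emph{rich}.

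A copy $J$ of a basic graph is \emph{available} if $J\not\subseteq\Gamma$ and $|J\setminus(G\cup\Gamma)|\leq1$. At each step we perform the first applicable move of the following list.

\begin{enumerate}[label={\rm (M\arabic*)}]
\item A copy of $K_L$ is available. We buy it out.

\item A copy $J$ of $G_0$ is available. Since (M1) does not apply, its base lies in $\Gamma$, and hence in $A$. Its cell therefore does not lie in $A$.
\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item If the cell of $J$ is fresh, we make it a live cell, with the four meter edges as extra edges. We pay a fee of $|E(C)|+3$, which is not entered in the account.
\item If it coincides with a live cell, then $J$ gives the meter $j\in\{1,2\}$ new neighbors in $A$. We add these $2j$ edges and pay $j$ into the account of the cell.
\item If it is irregular, we buy it out.
\end{enumerate}

\item A copy $J$ of some $G_i$ or $G_i'$ is available. Since (M2) does not apply, all edges of $J$ outside its link lie in $\Gamma$. Hence each cell of $J$ lies in $A$ or coincides with a live cell, and at least one is live.
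\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item If the link joins two live ports, we add its $t^2$ edges and \emph{record} it. For each of the two ports we pay $\lambda/2$ into the account of its cell.
\item If the link joins a live port to $A$, then it gives the port $j\geq1$ new neighbors. We add these $tj$ edges and pay $tj-1$ for this port into the account of its cell.
\end{enumerate}

\item The graph $\Gamma$ contains a copy of some $G_\Pi$ whose root cell coincides with a live cell. We absorb this cell without payment, and call it \emph{clean}.
\end{enumerate}

The moves preserve two properties. All vertices in a slot of a live cell have the same extra neighbors, and the extra edges between live slots are exactly those of recorded links. This justifies the edge counts above. In particular, $j=t$ in (M3b) when the port has no neighbor in $A$, and the payment is then $\lambda$.

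After (M2a), every move that adds extra edges at a cell adds at most $t^2$ of them and pays at least one into its account. A live cell thus meets at most $4+t^2P=\Delta$ extra edges, so we always have a state.

\begin{lemma}\label{l-end}
The procedure ends with $A=V$, and the sum of all payments is at most $|G|$.
\end{lemma}
\begin{proof}
Every move enlarges $\Gamma$ or $A$, so the procedure ends. A move applied to an available copy $J$ puts $J$ into $\Gamma$. It therefore brings at least $|J\setminus\Gamma|-1$ new edges of $G$ into $\Gamma$. It pays at most this amount, by Lemma~\ref{l-price} for (M1) and (M2c), and by inspection otherwise. This proves the bound on the payments.

At the end, every copy of a basic graph with at most one edge outside $G\cup\Gamma$ lies in $\Gamma$. Hence so does every copy of a graph $G_\Pi$ in $G\cup\Gamma$. The base of such a copy lies in $A$, and so does its root cell, because (M4) does not apply. Thus $G\cup\Gamma$ is a true set of $h$. By Lemma~\ref{l-implicate}, it is the complete graph. Every $L$-subset of $V$ then spans a clique of $\Gamma$, and therefore $A=V$.
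\end{proof}

Let $Y$ be the set of all cells created by the procedure. They are pairwise disjoint, and each is rich or clean. The other $N(m-|Y|)$ vertices were bought out while fresh. For $x\in Y$, let $c(x)$ be the amount paid for $x$ in moves (M2b). While $x$ is live, its meter has at most $c(x)+2$ extra neighbors.

\begin{lemma}\label{l-clean}
Let $x$ be a clean cell.
\begin{enumerate}[label={\rm (\alph*)}]\itemsep0em
\item The final account of $x$ is at least $d\lambda+c(x)$.
\item Each port of $x$ belongs to exactly one recorded link. As long as neither end of this link is absorbed, the extra neighbors of the port, if there are any, are exactly the vertices of the other port of the link.
\end{enumerate}
\end{lemma}
\begin{proof}
When $x$ is absorbed, it is the root of a pattern, so each of its $2d$ ports has extra neighbors. The first move that gives extra neighbors to a port pays $\lambda/2$ for it in (M3a), or $\lambda$ in (M3b). This proves (a).

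The account of $x$ is less than $P=(2d+1)\lambda/2$, so each port received less than $\lambda$ in total. Hence the first move at the port recorded a link, and no second link was recorded there. Suppose that a move (M3b) occurred at the port before the other end of the link was absorbed. The first such move would have found no neighbor in $A$ and would have paid $\lambda$, a contradiction.
\end{proof}

The recorded links form a directed multigraph on $Y$ with arcs labeled by $1,\dots,d$. Its degrees are at most $2d+2$. Indeed, before its last link a cell has account less than $P$, and hence at most $2d$ link ends.

Extend $Y$ to a set $X$ of size $m$. By Lemma~\ref{l-clean}(b), the links between clean cells define $d$ partial injections. Extend them to an action $\sigma$ on $X$. We call $y\in Y$ \emph{good} if all cells within distance $r$ of $y$ in the multigraph of links are clean.

\begin{lemma}\label{l-good}
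Every good cell $y$ satisfies $c(y)\geq f(\sigma,y)$.
\end{lemma}
\begin{proof}
Let $B$ be the set of cells within distance $r$ of $y$, and let $x$ be the first of them to be absorbed. Consider the state just before this happens. Then $\Gamma$ contains a copy of some $G_\Pi$ whose root cell coincides with $x$, and no cell of $B$ is absorbed. We say that an element of $\Pi$ \emph{represents} a live cell if its cell coincides with it.

Suppose that an element $p$ at distance less than $2r$ from the root represents $z\in B$, and that a recorded link joins a port of $z$ to a cell $z'\in B$. Let $p'$ be the neighbor of $p$ at that port. The link between $p$ and $p'$ is contained in $\Gamma$, so the port has extra neighbors. By Lemma~\ref{l-clean}(b), they lie in $z'$, which is therefore live. The cell of $p'$ is a copy of $C$ in $\Gamma$ that meets $z'$. By Lemma~\ref{l-price}, $p'$ represents $z'$.

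Apply this along a shortest path from $x$ to $y$. We find an element $p$ within distance $r$ of the root that represents $y$. Now let $\omega$ be a word of length at most $r$. The walk of $\omega$ from $y$ along recorded links stays in $B$, so it is also the walk of $\omega$ in $\sigma$. Applying the previous paragraph along this walk, we see that $\omega p$ represents $\omega y$.

Different elements of $\Pi$ have disjoint cells. Hence $\omega$ fixes $y$ if and only if it fixes $p$, and the charge of $p$ is $f(\sigma,y)$. The meter of $y$ thus has at least $f(\sigma,y)+2$ extra neighbors.
\end{proof}

We can now add up the payments.

\begin{proof}[\textbf{Proof of Theorem~\ref{t-sim}}]
By Lemma~\ref{l-upper}, it remains to prove \eqref{e-lower}. Let $D$ be the number of rich cells plus $m-|Y|$. Including the fee, we paid at least $\kappa+c(x)$ for each clean cell $x$, and at least $Q=\kappa+\lambda/2$ for each rich cell. We also paid $Q$ for every $N$ vertices outside the cells.

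By the degree bound, at most $(2d+3)^rD$ points of $X$ are not good cells. Lemmas~\ref{l-end} and~\ref{l-good}, together with \eqref{e-lambda}, give
\[
|G|\ \geq\ \kappa m+\sum_{y\text{ good}}f(\sigma,y)+K(2d+3)^rD\ \geq\ \kappa m+\sum_{x\in X}f(\sigma,x)\ \geq\ \kappa m+\opt_f(m).
\]
The formula for $w_F$ follows by dividing \eqref{e-upper} and \eqref{e-lower} by $Nm$.
\end{proof}

\section{A universal local cost}
\label{sec:univ}

In this section we construct one local cost that runs all tests side by side. We first describe tests by words over a fixed alphabet.

Let $\Sigma$ consist of the six letters $a_1^{\pm1},a_2^{\pm1},a_3^{\pm1}$ and the three letters $\oplus,\ominus,\#$. Given an action of $a_1,a_2,a_3$, we write $\bar\alpha$ for the permutation named by the letter $\alpha$. For the last three letters, $\bar\alpha$ is the identity.

A \emph{program} is a nonempty word $\pi=\alpha_1\cdots\alpha_\ell$ over $\Sigma$. A \emph{model} of $\pi$ is an action of $a_1,a_2,a_3$ on a set $Y$, together with partial injections $c_1,\dots,c_\ell$ from $Y$ to $Y$. A position $i$ is a \emph{witness} for $y\in Y$ if $\alpha_i=\oplus$ and $c_iy=y$, or if $\alpha_i=\ominus$ and $c_iy$ is undefined or different from $y$. We say that $y$ \emph{passes} if the following hold.
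\begin{enumerate}[label={\rm (P\arabic*)}]\itemsep0em
\item We have $c_1y=y$, and $c_{i+1}y=c_i\bar\alpha_iy$ for all $i<\ell$. The latter means that both sides are undefined, or both are defined and equal.
\item For every occurrence of $\#$, there is a witness for $y$ between it and the previous $\#$, or the start of $\pi$ if there is no previous one.
\end{enumerate}
Let $\varphi(\pi)\in[0,1]$ be the infimum, over all models of $\pi$, of the fraction of points that do not pass. Put $R=4|\Sigma|=36$ and
\[
\beta^*=\sum_\pi R^{-|\pi|}\varphi(\pi).
\]
The weights of the programs of length $i$ add up to $4^{-i}$, so this series converges.

\begin{theorem}\label{t-univ}
There is a local cost $f^*$ with $\beta(f^*)=\beta^*$.
\end{theorem}

We define $f^*$, and then prove the two inequalities separately.

A \emph{mark} is the set of fixed points of a generator reserved for this purpose. Whether $\omega x$ belongs to a mark, and whether $\omega x=\omega'x$, is determined by the words that fix $x$. Every set whose complement does not have size one can be realized as a mark. Several marks encode a function with finitely many values.

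We use marks to give every point a \emph{letter} in $\Sigma$ and a \emph{color} in $\{1,\dots,R\}$. Four more marks are the set of \emph{first} points and the sets $\Undef$, $\Sat$ and $\Off$. The remaining generators are
\[
s,\quad p,\quad c,\quad a_1,a_2,a_3,\quad\text{and}\quad u_{\alpha,j}\ \ (\alpha\in\Sigma,\ 1\leq j\leq R).
\]
A point $x$ is \emph{last} if $sx$ is first. It is \emph{idle} if $sx=x$ and $x$ is not first. A \emph{row} is a sequence $y=(y_1,\dots,y_\ell)$ with $y_{i+1}=sy_i$, in which $y_1$ is the only first point and $y_\ell$ is the only last point. Rows are pairwise disjoint and contain no idle points. The letters of a row spell a program.

The cost $f^*(\sigma,x)$ is the number of conditions among (F1), (F2) and (T) below that fail at $x$. The first two force every program to appear on many rows.

\begin{enumerate}[label={\rm (F\arabic*)}]
\item For every $\alpha\in\Sigma$, one of the points $x,px,\dots,p^{R-1}x$ is first and last and has letter $\alpha$.
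\item Either $x$ is idle, or the following holds for every $\alpha\in\Sigma$, where $j$ is the color of $x$ and $u=u_{\alpha,j}$. The points $x$ and $ux$ have the same letter, and $ux$ is first if and only if $x$ is. If $x$ is not last, then $sx$ has color $j$ and $usx=sux$. If $x$ is last, then $sux$ is last, is not first, and has letter $\alpha$.
\end{enumerate}

The third condition runs the program of a row. We call $x$ \emph{returning} if $x\notin\Undef$ and $cx=x$. We call $x$ a \emph{witness} if it has letter $\oplus$ and is returning, or has letter $\ominus$ and is not returning. Condition (T) holds at idle points. At any other point of $\Off$, it holds if and only if the point is not first. At the remaining points it is the conjunction of the following requirements, where $\alpha$ is the letter of $x$.

\begin{enumerate}[label={\rm (T\arabic*)}]
\item If $x$ is not last, then $sx\notin\Off$.
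\item For each $g\in\{a_1^{\pm1},a_2^{\pm1},a_3^{\pm1}\}$, the point $gx$ has letter $\alpha$, is first if and only if $x$ is, and is last if and only if $x$ is. If $x$ is not last, then $gsx=sgx$.
\item If $x$ is first, then it is returning. If $x$ is not last, then $sx\in\Undef$ if and only if $\bar\alpha x\in\Undef$, and $sx\notin\Undef$ implies $csx=sc\bar\alpha x$.
\item If $x$ is first, then $x\notin\Sat$. If $\alpha=\#$, then $x\in\Sat$. If $x$ is not last, then $sx\in\Sat$ exactly when $\alpha\neq\#$ and $x$ is in $\Sat$ or is a witness.
\end{enumerate}

All conditions involve finitely many words, so $f^*$ is a local cost. For a given action on $m$ points, let $n_\pi$ denote the number of rows that spell $\pi$.

\begin{lemma}\label{l-rows}
At least $\varphi(\pi)n_\pi$ of the rows that spell $\pi$ contain a point at which {\rm (T)} fails.
\end{lemma}
\begin{proof}
Let $Y$ be the set of these rows, and assume that it is nonempty. We turn $Y$ into a model of $\pi=\alpha_1\cdots\alpha_\ell$. For $g\in\{a_1,a_2,a_3\}$ and $y,z\in Y$, put $gy=z$ if $gy_i=z_i$ for all $i$, and extend this partial injection to a permutation of $Y$. Put $c_iy=z$ if $y_i\notin\Undef$ and $cy_i=z_i$. If there is no such $z\in Y$, leave $c_iy$ undefined. Then $c_iy=y$ if and only if $y_i$ is returning.

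Suppose that (T) holds at all points of a row $y\in Y$. Then $y_1\notin\Off$, so by (T1) the whole row avoids $\Off$. By (T2), each generator $a_j^{\pm1}$ maps $y$ point by point onto a row of $Y$. Hence $\bar\alpha_iy_i=y'_i$ for all $i$, where $y'=\bar\alpha_iy$ is computed in the model.

By (T3) we have $c_1y=y$. For $i<\ell$, either both $y_{i+1}$ and $y_i'$ lie in $\Undef$, or neither does and $cy_{i+1}=scy'_i$. In the latter case, for every $z\in Y$, we have $cy_{i+1}=z_{i+1}$ if and only if $cy'_i=z_i$. This proves (P1). By (T4), a point of $y$ lies in $\Sat$ exactly when it is preceded by a witness with no $\#$ in between. This proves (P2), so $y$ passes. The lemma follows from the definition of $\varphi(\pi)$.
\end{proof}

\begin{lemma}\label{l-univ-lower}
Every action on $m$ points has total cost at least $\beta^*m$.
\end{lemma}
\begin{proof}
Let $D_\pi$ be the number of rows that spell $\pi$ and contain a point at which (F2) fails. For the empty word, put $n_\emptyset=m$, and let $D_\emptyset$ be the number of points at which (F1) fails. We claim that
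\begin{equation}\label{e-parents}
Rn_{\pi\alpha}\geq n_\pi-D_\pi
\end{equation}
for every word $\pi$ and every letter $\alpha$.

For the empty word, this holds because a one-point row serves at most $R$ points in (F1). Now suppose that (F2) holds on a whole row that spells $\pi$. Then the row has a single color $j$, and $u_{\alpha,j}$ maps it onto the initial segment of a row that spells $\pi\alpha$. As $u_{\alpha,j}$ is injective, each row that spells $\pi\alpha$ arises in this way at most once for each color. This proves \eqref{e-parents}.

Put $\delta_\pi=\max\{0,R^{-|\pi|}m-n_\pi\}$. Then $\delta_\emptyset=0$, and \eqref{e-parents} gives $\delta_{\pi\alpha}\leq(\delta_\pi+D_\pi)/R$. Summing over all $\pi$ and $\alpha$ gives $\sum\delta_\pi\leq\frac14\sum(\delta_\pi+D_\pi)$. All these sums are finite, so $\sum\delta_\pi\leq\frac13\sum D_\pi$. By Lemma~\ref{l-rows}, the total cost is at least
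\[
\sum_\pi D_\pi+\sum_{\pi\neq\emptyset}\varphi(\pi)n_\pi\ \geq\ \sum_\pi D_\pi+\beta^*m-\sum_\pi\delta_\pi\ \geq\ \beta^*m .\qedhere
\]
\end{proof}

\begin{lemma}\label{l-univ-upper}
For every $k\geq1$ and $\varepsilon>0$ we have $\beta(f^*)\leq\beta^*+\varepsilon+k4^{-k}$.
\end{lemma}
\begin{proof}
For each program $\pi$ of length at most $k$, choose a model in which at most a $\varphi(\pi)+\varepsilon$ fraction of the points do not pass. Let $m$ be a multiple of $R^k$ times the product of the sizes of these models. For each such $\pi$, create $R^{-|\pi|}m$ rows that spell $\pi$, each being a cycle of $s$. These rows occupy $m\sum_{i\leq k}i4^{-i}<m$ points. Add idle points to reach a total of $m$.

There are $m/R$ one-point rows with each letter. Let $p$ consist of $m/R$ cycles of length $R$, each containing one such row for every letter. Then (F1) holds everywhere.

For $|\pi|<k$, divide the rows that spell $\pi$ equally among the $R$ colors. Let $u_{\alpha,j}$ map those of color $j$ bijectively onto the initial segments of the rows that spell $\pi\alpha$. For fixed $\alpha$ and $j$ this defines a partial injection, which we extend to a permutation. Then (F2) fails only on the rows of length $k$, which contain $k4^{-k}m$ points.

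Finally, identify the rows that spell $\pi$ with the points of a disjoint union of copies of the chosen model. Let $a_j$ map $y_i$ to $(a_jy)_i$. Let $c$ map $y_i$ to $(c_iy)_i$ when $c_iy$ is defined, and put $y_i$ into $\Undef$ otherwise. Extend these maps to permutations. Define $\Sat$ along each row by the recursion in (T4), and let $\Off$ be the union of the rows that do not pass. Then (T) fails exactly once on each row that does not pass, and nowhere else.

The total cost is at most $(\beta^*+\varepsilon+k4^{-k})m$. In the disjoint union of two copies of this structure, the complement of every intended mark has even size. All marks can thus be realized as sets of fixed points.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t-univ}}]
Lemma~\ref{l-univ-lower} gives $\beta(f^*)\geq\beta^*$. The reverse inequality follows from Lemma~\ref{l-univ-upper} by letting $k\to\infty$ and $\varepsilon\to0$.
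\end{proof}

\section{A non-computable limit}
\label{sec:main}

From now on, $F$ is the graph obtained by applying Theorem~\ref{t-sim} to $f^*$, and $v=|V(F)|$. Thus $F$ is connected and
\begin{equation}\label{e-wF}
w_F=(\kappa+\beta^*)/N .
\end{equation}
Our main theorem is the following.

\begin{theorem}\label{t-main}
The connected graph $F$ has the following properties.
\begin{enumerate}[label={\rm (\roman*)}]\itemsep0em
\item The real $w_F$ is Turing equivalent to the halting problem. In particular, it is not computable.
\item No algorithm enumerates a set of rationals whose supremum is $w_F$.
\item For every computable, nondecreasing and unbounded function $g$ from the positive integers to the positive integers, $\wsat(n,F)\geq w_Fn+n/g(n)$ holds for all large $n$.
\end{enumerate}
\end{theorem}

Since algebraic numbers are computable, (i) implies that $w_F$ is transcendental. For the proof, we first translate Turing machines into programs.

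\begin{lemma}\label{l-program}
There is an algorithm that, given a Turing machine $M$, outputs a program $\pi_M$ and a rational $\varepsilon_M\in(0,1]$ such that $\varphi(\pi_M)=0$ if $M$ halts, and $\varphi(\pi_M)\geq\varepsilon_M$ otherwise.
\end{lemma}
\begin{proof}
Take the test and the number $\varepsilon$ from Theorem~\ref{t-bclv}. We may assume that $\varepsilon\leq1$ and that the test has generators $g_0,\dots,g_{d-1}$ with $d\geq3$. Let $r$ bound the lengths of its words.

We first reduce the rank to three. Given an action of $a_1,a_2,a_3$ on $Y$, put $g_i=a_2^{-i}a_1a_2^i$, and let $Z$ be the set of fixed points of $a_3$. The new test makes two demands at a point $y$.
\begin{itemize}\itemsep0em
\item One of $y,a_2y,\dots,a_2^{d-1}y$ lies in $Z$.
\item If $y\in Z$, then the original test holds at $y$, and $\omega y\in Z$ for every word $\omega$ of length at most $r$ in the $g_i$.
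\end{itemize}
A perfect action of the original test on $X$ gives a perfect action of the new one on $X\times\mathbb{Z}_d$. Namely, put $a_1(x,j)=(g_jx,j)$ and $a_2(x,j)=(x,j+1)$, and let $a_3$ fix the layer $j=0$ and permute the other layers cyclically.

Suppose that $M$ does not halt, and that the new test rejects $b$ points of $Y$. Then $|Y|\leq d|Z|+b$. Keep the arcs of the $g_i$ that have both ends in $Z$, and extend them to permutations of $Z$. In this action, the original test holds at each point of $Z$ that the new test did not reject. Hence $b\geq\varepsilon|Z|$, and so $b\geq\varepsilon|Y|/(d+1)$.

Now write the new test in conjunctive normal form. Encode the literal $\omega y=y$ by the string $\omega\oplus\omega^{-1}$, and its negation by $\omega\ominus\omega^{-1}$. Concatenate the literals of each clause, and end each clause with $\#$. This gives a program $\pi_M=\alpha_1\cdots\alpha_\ell$. At the position $i$ of the symbol $\oplus$ or $\ominus$ of a literal, the product $\gamma_i=\bar\alpha_1\cdots\bar\alpha_{i-1}$ equals the word $\omega$ of that literal.

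If $M$ halts, then a perfect action with $c_i=\gamma_i$ is a model in which all points pass. Suppose that $M$ does not halt, and consider a model on $Y$ in which $q$ points do not pass. Let $E_i$ be the set of points at which $c_i$ is undefined or differs from $\gamma_i$. By (P1), we have $|E_1|\leq q$ and $|E_{i+1}|\leq|E_i|+q$. By (P2), every passing point outside $\bigcup_iE_i$ satisfies the test. Thus at most $q+\sum_{i\leq\ell}iq\leq2\ell^2q$ points are rejected. We may therefore take $\varepsilon_M=\varepsilon/(2\ell^2(d+1))$.
\end{proof}

Next we show that a sufficiently precise value of $w_F$ reveals whether a given machine halts.

\begin{lemma}\label{l-decide}
There are a computable map $M\mapsto\theta_M$ into the rationals in $(0,1]$ and an algorithm $\mathcal{A}$ with the following property. Given a machine $M$ and a rational $\xi$ with $|\xi-w_F|<\theta_M$, the algorithm terminates and correctly decides whether $M$ halts.
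\end{lemma}
\begin{proof}
For $|\pi|\leq k$, let $\varphi_k(\pi)$ be the least fraction of non-passing points in a model of $\pi$ with at most $k$ points. For $|\pi|>k$, put $\varphi_k(\pi)=1$. Then $\varphi_k(\pi)$ decreases to $\varphi(\pi)$ as $k$ grows. Hence the numbers $\beta_k=\sum_\pi R^{-|\pi|}\varphi_k(\pi)$ form a computable sequence of rationals that decreases to $\beta^*$.

Put $\theta_M=R^{-|\pi_M|}\varepsilon_M/(2N)$. The algorithm searches for an index $k$ with $(\kappa+\beta_k)/N<\xi+\theta_M$. Such an index exists by \eqref{e-wF}, and it satisfies
\[
R^{-|\pi_M|}\big(\varphi_k(\pi_M)-\varphi(\pi_M)\big)\ \leq\ \beta_k-\beta^*\ <\ 2N\theta_M=R^{-|\pi_M|}\varepsilon_M .
\]
By Lemma~\ref{l-program}, $M$ halts if and only if $\varphi_k(\pi_M)<\varepsilon_M$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t-main}}]
Lemma~\ref{l-decide} reduces the halting problem to $w_F$. Conversely, $w_F$ is the infimum of the computable sequence $W(n)$ by Lemma~\ref{l-alon}, so a halting oracle computes it. This proves (i). An enumeration as in (ii), together with the upper bounds $W(n)$, would make $w_F$ computable. This proves (ii).

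For (iii), fix $g$. For a computable sequence of machines $M_1,M_2,\dots$, write $\theta_j=\theta_{M_j}$. Let $n_j$ be the least integer $n\geq\max\{j,v\}$ with $1/g(n)+v^2/n\leq\theta_j/2$, and put $n_j'=\lceil2vn_{j+1}/\theta_j\rceil$. These numbers are computable from $j$ and an index of the sequence.

By the recursion theorem, we can choose the sequence so that $M_j$ behaves as follows. It computes $\xi_j=W(n_j')$, runs $\mathcal{A}$ on $(M_j,\xi_j)$, and halts if and only if $\mathcal{A}$ answers that $M_j$ does not halt. Then $\mathcal{A}$ cannot give the correct answer on this input. By Lemma~\ref{l-decide}, we have $|\xi_j-w_F|\geq\theta_j$. Since $\xi_j\geq w_F$, this means $\xi_j\geq w_F+\theta_j$.

Let $n\geq n_1$. Since $n_j\geq j$, there is an index $j$ with $n_j\leq n<n_{j+1}$. Lemma~\ref{l-alon}(b) gives
\[
W(n)\ \geq\ W(n_j')-\frac{vn}{n_j'}\ \geq\ w_F+\frac{\theta_j}{2}\ \geq\ w_F+\frac1{g(n)}+\frac{v^2}{n},
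\]
where the last step uses $n\geq n_j$ and the monotonicity of $g$. Multiplying by $n$ proves (iii).
\end{proof}

\begin{remark}
The graph $F$ is explicit, though very large. Theorem~\ref{t-bclv} enters only its analysis. By the first main theorem of~\cite{BCLV}, the Aldous--Lyons conjecture would make $\beta(f)$ computable for every local cost $f$. Any proof that $\beta(f^*)$ is not computable must therefore refute that conjecture.
\end{remark}

\section{Conclusions and open problems}

We showed that the circular rules of a single connected graph can simulate any local optimization problem on finite actions. Applied to a universal problem, this gives a weak saturation limit that encodes the halting problem, and an error term that exceeds every effective sublinear bound.

We did not determine the set of all weak saturation limits. Each of them is the infimum of a computable sequence of rationals by Lemma~\ref{l-alon}, and every rational number that is at least $3/2$ occurs~\cite{AH25}. We end with three questions.

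\begin{qu}
Is every real number that is at least $3/2$ and is the infimum of a computable sequence of rationals a weak saturation limit?
\end{qu}

\begin{qu}
Is $w_F$ computable for every graph $F$ of minimum degree three?
\end{qu}

\begin{qu}
Can the limits of Shapira and Tyomkyn~\cite{ST23} be non-computable for hypergraphs whose weak saturation number grows superlinearly?
\end{qu}

\end{document}
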